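\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{Definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title[Circle actions on simply connected 6-manifolds]{Circle actions on simply connected six dimensional manifolds and Hilbert's tenth problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simply connected 4-manifolds that admit a smooth circle action form a short list. In this paper, we show that there is no such description in dimension 6: no algorithm decides whether a closed simply connected 6-manifold admits a non-trivial circle action. Specifically, to each integer polynomial we associate a simply connected spin 6-manifold that admits a non-trivial circle action, smooth or continuous, if and only if the polynomial has an integer zero. We also characterize, by lattice data, the simply connected 6-manifolds without odd cohomology that admit a semifree circle action with a fixed point set of dimension at most 2.
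\end{abstract}

\maketitle

\section{Introduction}

The question of which manifolds admit a circle action has good answers in low dimensions. Raymond settled it for 3-manifolds \cite{R}. By the work of Fintushel \cite{F1,F2} and the Poincar\'e conjecture, a closed simply connected 4-manifold with a non-trivial smooth circle action is a connected sum of copies of $S^4$, $\CP^2$, $\overline{\CP^2}$, and $S^2\times S^2$. Koll\'ar decided which simply connected 5-manifolds admit a fixed-point-free circle action, in terms of the second homology and the second Stiefel--Whitney class \cite{K}.

In dimension 6, the simply connected manifolds with torsion-free homology were classified by Wall \cite{W2} and Jupp \cite{Ju}, and there are partial results on their circle actions. Jang classified the signs and weights that occur for actions on oriented 6-manifolds with isolated fixed points \cite{Ja}. Dessai and Wiemeler determined the complete intersections of this dimension that admit a smooth circle action \cite{DW}. Puppe proved that many simply connected 6-manifolds admit no circle action, and that in a precise sense most do not \cite{P2,P3,P4}. What has been missing is a criterion, like those of Fintushel and Koll\'ar, that tells whether a given 6-manifold admits one.

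In this paper, we prove that no effective criterion exists. Let $\cM$ be the class of closed simply connected oriented smooth 6-manifolds with torsion-free homology and $b_3=0$. The \textbf{invariants} of $M\in\cM$ are the group $H^2(M;\Z)$, the trilinear cup product form $\mu$, the linear form given by $p_1(M)$, and the class $w_2(M)$. They amount to a finite list of integers and determine $M$ up to diffeomorphism. We take this list as the input describing $M$.

\begin{theorem}\label{t11}
There is no algorithm that decides whether a closed simply connected smooth 6-manifold admits a non-trivial circle action. This holds both for smooth and for continuous actions. Moreover, for every sufficiently large integer $b$, it holds already for the spin manifolds in $\cM$ with $p_1=0$ and $b_2=b$.
\end{theorem}

Theorem \ref{t11} comes from a more precise statement, by which every Diophantine equation is a question about circle actions in dimension 6. Recall that an action is \textbf{semifree} if it is free outside its fixed point set.

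\begin{theorem}\label{t12}
From a polynomial $P\in\Z[\theta_1,\dots,\theta_n]$ one can compute the invariants of a spin manifold $M_P\in\cM$ with $p_1(M_P)=0$, for which the following are equivalent.
\begin{enumerate}[(1)]
\item $P$ has a zero in $\Z^n$.
\item $M_P$ admits a smooth semifree circle action whose fixed point set consists of $b_2(M_P)+1$ two-spheres with trivial normal bundles.
\item Some closed topological manifold with the integral cohomology ring of $M_P$ admits a non-trivial continuous circle action.
\end{enumerate}
\end{theorem}

The fixed point data in (2) is known in advance, and all of its weights equal 1. The difficulty is therefore not in listing the possible fixed point data, but in recognizing the manifolds that carry it.

The actions in (2) are special cases of a classification, which we now describe. Let $F$ be a non-empty finite disjoint union of points, each labeled by a sign $\epsilon$, and of oriented 2-spheres, each labeled by an integer $c$. Let $\Gamma=H^*(F;\Z)$. An element $y\in\Gamma$ is an integer $x$ at each point, and is a class $x+z\omega$ on each sphere, where $\omega$ is the positive generator of $H^2(S^2;\Z)$. Put
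\[
\int y=\sum_{\text{points}}\epsilon x+\sum_{\text{spheres}}(z-cx).
\]
The bilinear form $\int yy'$ is unimodular. A \textbf{Lagrangian} is a direct summand $L\subset\Gamma$ of half the rank, which contains $1$ and on which this form vanishes. Let $\rho\in\Gamma$ be $3$ at the points and $2+2c\omega$ on the spheres. Let $w\in\Gamma$ be $1$ at the points and $c\omega$ on the spheres. The \textbf{invariants of $L$} are
\[
H=L/\Z1,\qquad \mu(y,y',y'')=\int yy'y'',\qquad p_1(y)=\int\rho y,\qquad w_2=w \bmod 2 .
\]
The proof of Proposition \ref{p31} shows that $p_1$ is well defined on $H$, and that $w\bmod 2$ lies in $L/2L$ and so defines an element of $H/2H$.

\begin{theorem}\label{t13}
A manifold $M\in\cM$ admits a smooth semifree circle action whose fixed components have dimension at most 2 if and only if its invariants are isomorphic to the invariants of a Lagrangian.
\end{theorem}

\begin{exa}
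Let $F$ consist of two spheres labeled $2$ and $-2$, and let $L$ be generated by $1$ and $y=(\omega,\,\omega-1)$. Then $\int1=\int y=\int y^2=0$, while $\int y^3=1$ and $\int\rho y=4$. These are the invariants of $\CP^3$, and $L$ comes from the action $g\cdot[z_0:z_1:z_2:z_3]=[z_0:z_1:gz_2:gz_3]$.
\end{exa}

The actions in Theorem \ref{t12} fix 2-spheres. We do not know whether the problem stays undecidable when only actions with isolated fixed points are allowed.

The idea of Theorem \ref{t12} is the following. The group $H^2(M_P)$ is the sum of a space of polynomials and a space of linear functionals on their products. Evaluating at a suitable list of integer points produces a Lagrangian, and hence an action. We arrange that the list must contain a zero of $P$. Conversely, any action deforms the cohomology ring. We show that the relevant part of this deformation is determined by a single integer $\kappa$, and that $\kappa=\pm1$ because each subgroup $\Z_p$ acts non-trivially. The weights of degree 2 classes at a fixed component then give an integer zero of $P$.

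Viewing an action as a deformation of the cohomology ring, and excluding actions by a cup length argument modulo $p$, are ideas of Puppe \cite{P1,P3,P4}. Adding variables in order to control the deformations of a finite algebra is similar in spirit to a construction of Jelisiejew \cite{Je}. Semifree actions in other dimensions were studied through their orbit spaces in \cite{HKS}. The closest undecidability results in the literature concern embeddings and immersions, and they also rest on Hilbert's tenth problem \cite{NW,MW}. By contrast, the diffeomorphism problem for closed simply connected manifolds of dimension at least 5 is decidable \cite{NW}.

The paper is organized as follows. Section \ref{s2} collects the results that we quote, and two consequences of the localization theorem. In Section \ref{s3}, we build a manifold $M_L$ from each Lagrangian and define $M_P$. In Section \ref{s4}, we find relations that hold in the equivariant cohomology of every action on $M_P$. Section \ref{s5} contains the proofs of Theorems \ref{t11}, \ref{t12}, and \ref{t13}.

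\section{Background}\label{s2}

We use the classification of 6-manifolds in the following form.

\begin{theorem}\cite{W2,Ju}\label{t21}
Two manifolds in $\cM$ with isomorphic invariants are diffeomorphic. If $\mu$ is an integral symmetric trilinear form on a finitely generated free abelian group $H$, and $\mu(y,y,y)\equiv0\pmod 6$ for all $y$, then $(H,\mu)$ is realized by a spin manifold in $\cM$ with $p_1=0$.
\end{theorem}

Wall's conditions for realization are $p_1(y)\equiv4\mu(y,y,y)\pmod{24}$ and $\mu(y,y,y')\equiv\mu(y,y',y')\pmod2$. Both follow from the stated congruence when $p_1=0$.

\begin{theorem}\cite{W1}\label{t22}
If $Q$ is a connected sum of $S^2$-bundles over $S^2$, then every isometry of the intersection form of $Q$ is induced by a diffeomorphism.
\end{theorem}

\begin{theorem}\emph{[Davis--Putnam--Robinson--Matiyasevich]} \cite{M}\label{t23}
There is an integer polynomial $G(t,\theta_1,\dots,\theta_n)$ such that no algorithm decides, given $t\in\Z$, whether $G(t,\cdot)$ has a zero in $\Z^n$.
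\end{theorem}

For the rest of this section, let the circle act continuously on a closed connected oriented topological 6-manifold $N$, and assume that $H^*(N;\Z)$ is torsion-free and vanishes in odd degrees. We use \v Cech cohomology. Let $u\in H^2(BS^1;\Z)$ be the Euler class of the standard representation. The Serre spectral sequence degenerates, so $H^*_{S^1}(N;\Z)$ is a free $\Z[u]$-module whose quotient by $u$ is $H^*(N;\Z)$. Since there is no $u$-torsion, the localization theorem takes the following form.

\begin{theorem}\emph{[Localization]} \cite{AP,Hs,AB}\label{t24}
\begin{enumerate}[(1)]
\item The restriction $H^*_{S^1}(N;\Q)\to H^*(N^{S^1}\times BS^1;\Q)$ is injective, and it is bijective once $u$ is inverted.
\item For each prime $p$, the restriction $H^*_{S^1}(N;\F_p)\to H^*(N^{\Z_p}\times B\Z_p;\F_p)$ is injective.
\item If the action is smooth, then $\int_N\alpha=\sum_F\int_F\alpha|_F/e(\nu_F)$ for every equivariant class $\alpha$. Here $F$ runs over the fixed components and $e(\nu_F)$ is the equivariant Euler class of the normal bundle.
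\end{enumerate}
\end{theorem}

Put $R=H^*_{S^1}(N;\Z)/(u-1)$, and let $R_j\cong H^{2j}_{S^1}(N;\Z)$ be the image of the classes of degree $2j$. Then
\[
\Z=R_0\subset R_1\subset R_2\subset R_3=R
\]
is a multiplicative filtration whose associated graded ring is $H^*(N;\Z)$. We write $\int$ for the projection $R\to R/R_2=H^6(N;\Z)=\Z$.

\begin{lemma}\label{l25}
\begin{enumerate}[(1)]
\item Each $y\in R_1$ satisfies a monic polynomial all of whose roots are integers.
\item If the action is effective, $p$ is a prime, and $y_1,y_2,y_3\in R_1$, then
\[
(y_1^p-y_1)(y_2^p-y_2)(y_3^p-y_3)\in pR .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be $S^1$ or $\Z_p$, and let $F=N^K$. A class $y\in H^2_{S^1}(N;\Z)$ restricts on $F\times BK$ to $y_F+mu$. Here $y_F\in H^2(F;\Z)$, and $m$ is a locally constant function on $F$ with values in $\Z$ or $\Z_p$, respectively.

For (1), take $K=S^1$. The function $m$ has finitely many values $m_i$, and $\prod_i(y-m_iu)^4$ restricts to a multiple of $y_F^4=0$. Apply Theorem \ref{t24}(1).

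For (2), take $K=\Z_p$. Then $F$ is a proper closed subset of the connected manifold $N$, so $H^6(F;\F_p)=0$. Modulo $p$, the class $y^p-u^{p-1}y$ restricts to $y_F^p-u^{p-1}y_F$, which is a multiple of $y_F$. A product of three such classes thus restricts to zero. Apply Theorem \ref{t24}(2).
\end{proof}

\section{The manifolds $M_L$ and $M_P$}\label{s3}

In this section, we first realize each Lagrangian by a semifree action.

\begin{pro}\label{p31}
For every Lagrangian $L\subset H^*(F;\Z)$, there is a manifold $M_L\in\cM$ with the invariants of $L$, and a smooth semifree circle action on $M_L$ with fixed point set $F$. The normal bundle of a sphere labeled $c$ has Chern number $c$.
\end{pro}

\begin{proof}
Let $\nu$ be the complex vector bundle over $F$ which has rank 3 at the points, and has rank 2 and Chern number $c$ on the spheres. Let the circle act by scalars, and put $E=S(\nu)/S^1$. The ring $H^*(E)$ is the quotient of $H^*_{S^1}(F)$ by $e(\nu)$, which is $u^3$ at a point and $u^2+cu\omega$ on a sphere. Setting $u=1$ identifies $H^{2j}_{S^1}(F)$ with $\Gamma$ for each $j\ge1$. Thus $H^2(E)=\Gamma$. We orient $E$ so that evaluation on its fundamental class is the functional $\int$ on $H^4_{S^1}(F)=\Gamma$. The intersection form of $E$ is then $\int yy'$.

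Since $L$ exists, this form has signature zero, so there are equally many points of each sign. The connected sum $Q$ of the components of $E$ is therefore a connected sum of $S^2$-bundles over $S^2$. It bounds a boundary connected sum $W_0$ of $D^3$-bundles over $S^2$. The image of $H^2(W_0)$ in $H^2(Q)=\Gamma$ is a direct summand of half the rank on which the form vanishes.

Any two such summands differ by an isometry. Indeed, given one of them, say $L$, choose a basis of $\Gamma/L$ in which at most the first vector has odd square, and take the dual basis of $L$. Lift the basis of $\Gamma/L$ to $\Gamma$, and correct the lifts by elements of $L$ so that they are pairwise orthogonal with squares 0 or 1. The resulting Gram matrix depends only on the rank and the parity of the form. By Theorem \ref{t22}, we may therefore identify $\partial W_0$ with $Q$ so that the image of $H^2(W_0)$ is $L$.

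Attach 4-handles to $W_0$ along the 3-spheres that separate the summands of $Q$. We obtain a simply connected oriented 5-manifold $W$ with boundary $E$, which has handles of index 0, 2, and 4 only. The restriction $H^*(W)\to H^*(E)$ is injective. Its image in degree 2 is $L$. By Lefschetz duality, its image in degree 4 is the kernel of evaluation on $E$.

Because $1\in L$, the circle bundle $S(\nu)\to E$ extends over $W$. Let $M_L$ be the union of the total space of the extension with the disc bundle $D(\nu)$. It has a smooth semifree action with fixed point set $F$. It is simply connected, since $W$ is simply connected and the circle fiber is null-homotopic in $S(\nu)$.

The map $H^*_{S^1}(F)\to H^*(E)$ is onto. By the Mayer--Vietoris sequence, $H^*_{S^1}(M_L)$ is the subring of $H^*_{S^1}(F)$ formed by the classes whose image in $H^*(E)$ extends over $W$. In degrees 0, 2, 4, and at least 6, this subring is identified with
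\[
\Z1\ \subset\ L\ \subset\ \ker\textstyle\int\ \subset\ \Gamma ,
\]
and the inclusions are multiplication by $u$. Each group is a direct summand of the next. By the Gysin sequence, $H^*(M_L;\Z)$ is the associated graded ring, so $M_L\in\cM$. Orient $M_L$ by $\int$. Then $H^2(M_L;\Z)=L/\Z1$, with trilinear form $\int yy'y''$. Finally, the equivariant classes $p_1$ and $w_2$ restrict on $F$ to those of $TF\oplus\nu$, which are $\rho$ and $w\bmod2$. Restriction is injective both integrally and modulo 2, so $M_L$ has the invariants of $L$.
\end{proof}

We turn to the definition of $M_P$. Replacing $P$ by
\[
(1-\theta_{n+1})^2P^2+\theta_{n+1}^2+\theta_{n+2}^2
\]
does not affect the existence of an integer zero. We may thus assume that $P$ has degree at least 2 and takes both of the values 1 and 2 at integer points. We again write $n$ for the number of its variables.

Introduce variables $a,b,\eta_0,\eta_1,\eta_2$. Let $\Phi_0$ be the set consisting of the following polynomials:
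\begin{enumerate}[(i)]
\item $P$, and the non-constant monomials in $\theta_1,\dots,\theta_n$ of degree at most $\deg P$;
\item $a$, $b$, and $Pa$;
\item $\eta_0$, and the polynomials $v$, $v^2$, $v+\eta_0$, $v\eta_0$, $v(v+\eta_0)$ for each $v$ in $\{\theta_1,\dots,\theta_n,\eta_1,\eta_2\}$.
\end{enumerate}
Introduce another variable $s$, and put $\Phi=\Phi_0\cup\{s\}\cup s\Phi_0$. Lastly, introduce a variable $\sigma_f$ for each $f\in\Phi$, and six variables $\tau_1,\dots,\tau_6$. Let $V$ be the $\Q$-vector space spanned by
\[
1,\qquad f,\ \ \sigma_f,\ \ f\sigma_f\quad(f\in\Phi),\qquad \tau_1,\dots,\tau_6 .
\]
No monomial that occurs in $V$ is divisible by $ab$ or by $\eta_1\eta_2$. The variables $a$ and $b$ will detect a zero of $P$, and $\eta_1$ and $\eta_2$ will fix the scale $\kappa$. The other new variables serve to make the deformation rigid.

Each $f\in V$ can be written uniquely as
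\[
f=f_0+a(f_1+Pf_2)+bf_3,
\]
where $f_0$ is free of $a$ and $b$, and $f_1,f_2,f_3$ are polynomials in $s$ and the $\sigma$'s alone. Define a symmetric bilinear product on $V$ by deleting the terms that contain $Pab$:
\[
f*g=fg-Pab\,(f_2g_3+g_2f_3).
\]
Let $Y$ be the span of all $f*g$. It contains $V$, since $1*f=f$. Let $V_\Z\subset V$ be the lattice of polynomials that take integer values at all integer points.

\begin{lemma}\label{l32}
\begin{enumerate}[(1)]
\item In any element of $Y$, the monomials divisible by $ab$ do not involve $\theta_1,\dots,\theta_n$.
\item If $f,g\in V_\Z$, then at integer points $f*g$ takes integer values and $f*f-f$ takes even values.
\end{enumerate}
\end{lemma}

\begin{proof}
The part of $f*g$ divisible by $ab$ is $ab(f_1g_3+g_1f_3)$, which proves (1). Let $f\in V_\Z$. Setting $a$ or $b$ or both equal to zero shows that $bf_3$ and $a(f_1+Pf_2)$ are integer-valued. Comparing points with $P=1$ and $P=2$ shows that $af_2$ is integer-valued. Hence $f*g$ is integer-valued, and so is $\frac12(f^2-f*f)=P\cdot af_2\cdot bf_3$. This proves (2).
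\end{proof}

Let $\Lambda\subset\operatorname{Hom}(Y,\Q)$ be the group generated by the evaluations at integer points. Let $C$ be the set of integer points with all coordinates in $[0,D]$, where $D$ is the largest degree of an element of $Y$. By Newton interpolation, the evaluations at the points of $C$ already generate $\Lambda$. Thus $\Lambda$ is a computable lattice of rank $\dim Y$. Let $\Lambda_0\subset\Lambda$ consist of the functionals that vanish on $V$. It spans the dual of $Y/V$.

\begin{Definition}\label{d33}
Choose any integer $k\ge2|C|$, and put
\[
X=V_\Z/\Z,\qquad Z=\Lambda_0\oplus\Z^{k-\dim Y},
\]
where the second summand of $Z$ is regarded as acting on $Y$ by zero. Let $\mu$ be the symmetric trilinear form on $X\oplus Z$ with
\[
\mu(z,f,g)=z(f*g)\qquad(z\in Z,\ f,g\in V_\Z),
\]
which vanishes on triples from $X$ and on triples with at least two entries in $Z$. We let $M_P\in\cM$ be the spin manifold with second cohomology $X\oplus Z$, trilinear form $\mu$, and $p_1=0$.
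\end{Definition}

The form is well defined because $Z$ annihilates $V$. By Lemma \ref{l32}(2) it is integral, and $\mu(f+z,f+z,f+z)=3z(f*f-f)$ is divisible by 6. Hence $M_P$ exists, by Theorem \ref{t21}. Its invariants can be computed from $P$ and $k$ by linear algebra, and $b_2(M_P)=k-1$.

\begin{pro}\label{p34}
If $P$ has an integer zero, then $M_P$ admits a smooth semifree circle action whose fixed point set consists of $k$ two-spheres with trivial normal bundles.
\end{pro}

\begin{proof}
Let $P(\theta^\circ)=0$. List the points of $C$ with $ab=0$, and also all points obtained from points of $C$ by replacing $\theta$ with $\theta^\circ$. Allowing repetitions, we get integer points $q_1,\dots,q_k$. The polynomial $Pab$ vanishes at each of them, so
\begin{equation}\label{e31}
(f*g)(q_i)=f(q_i)g(q_i)\qquad(f,g\in V).
\end{equation}
For $h\in Y$, Lemma \ref{l32}(1) shows that
\[
h(\theta,a,b,\xi)-h(\theta,a,0,\xi)-h(\theta,0,b,\xi)+h(\theta,0,0,\xi)
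\]
is independent of $\theta$, where $\xi$ denotes the remaining coordinates. Comparing with $\theta=\theta^\circ$, we see that evaluation at any point of $C$ is an integer combination of the evaluations at the $q_i$. The latter therefore generate $\Lambda$.

It follows that $f\mapsto(f(q_i))_i$ embeds $V_\Z$ as a direct summand $U\subset\Z^k$ containing $(1,\dots,1)$. Let $U^\perp\subset\Z^k$ be its orthogonal complement. The map sending $(z_i)$ to the functional $h\mapsto\sum z_ih(q_i)$ takes $U^\perp$ onto $\Lambda_0$, and its kernel has rank $k-\dim Y$. Hence $U^\perp\cong Z$, compatibly with the action on $Y$.

Let $F$ be $k$ spheres labeled $0$. Then $L=U\oplus U^\perp\omega$ is a Lagrangian, and $L/\Z1\cong X\oplus Z$. For $y=(x_i+z_i\omega)_i\in L$ we have $\int y^3=3\sum z_ix_i^2$. By \eqref{e31}, the trilinear form of $L$ is $\mu$. Since $\rho=2$ and $w=0$, its other invariants vanish. So $M_P$ is diffeomorphic to $M_L$, by Proposition \ref{p31} and Theorem \ref{t21}.
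\end{proof}

\section{Relations in the equivariant cohomology of $M_P$}\label{s4}

Throughout this section, the circle acts continuously and effectively on a closed topological manifold $N$, and we identify $H^*(N;\Z)$ with $H^*(M_P;\Z)$. We tensor the filtered ring $R$ of Section \ref{s2} and the groups $X$ and $Z$ with $\Q$, keeping the same notation. Elements of the original lattices are called \textbf{integral}.

Choose a linear map $V\to R_1$, $f\mapsto[f]$, which lifts $V\to X$, sends 1 to 1, and sends $V_\Z$ to integral elements. Let $Z^+\subset R_1$ be the preimage of $Z$, so that $R_1=[V]+Z^+$. If $\zeta\in Z^+$ lifts $z$, then
\begin{equation}\label{e41}
\int\zeta[f][g]=z(f*g),\qquad\text{and}\qquad\int\zeta\zeta'y=0\quad(\zeta'\in Z^+,\ y\in R_1).
\end{equation}
We denote products in $H^4(N;\Q)$ by $\cup$. By Poincar\'e duality, $z\cup z'=0$, and $f\cup g=0$ if and only if $f*g\in V$. The class $z\cup f$ is determined by the linear form $g\mapsto z(f*g)$. We will often use that a quadratic expression in elements of $R_1$ lies in $R_1$ if it vanishes in $H^4(N;\Q)$.

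The spaces $V$ and $Y$ are graded by the monomials in $\tau_1,\dots,\tau_6$. Give $Z$ the dual grading, with its second summand in the trivial degree. For homogeneous $z\in Z$, let $I(z)$ be the set of indices that occur in its degree; it has at most two elements. The $\tau_j$ occur in $V$ only through terms $r\tau_j$ with $r\in\Q$. This gives the following facts.
\begin{enumerate}[(a)]
\item If $j\notin I(z)$, then $z\cup\tau_j=0$.
\item If $f\cup\tau_j=0$, then $f$ is constant. If $f\cup\tau_l=\tau_j\cup g$ with $j\ne l$, then $f=\beta\tau_j$ and $g=\beta\tau_l$ modulo constants, for some $\beta\in\Q$.
\item If $z$ and $f$ are homogeneous and $j\notin I(z)$, then $z\cup f=z_1\cup\tau_j$ for some homogeneous $z_1\in Z$ with $I(z_1)\subset I(z)\cup\{j\}$.
\item An element $y\in R_1$ lies in $Z^+$ if and only if $\int y\zeta[g]=0$ for all $\zeta\in Z^+$ and $g\in V$.
\end{enumerate}
For (c), define $z_1(\tau_jg)=z(f*g)$ for $g$ in the one homogeneous piece of $V$ on which the right side can be non-zero, and let $z_1$ vanish in the other degrees. Fact (d) follows from \eqref{e41} and (b).

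Let $R'\subset R$ be the subalgebra generated by $R_1$. Our first lemma says that, as far as integration can see, $Z$ still has square zero in $R'$.

\begin{lemma}\label{l41}
There is a linear lifting $Z\to Z^+$, $z\mapsto\hat z$, such that $\int\hat z\hat z'r=0$ for all $z,z'\in Z$ and $r\in R'$. If $z$ is homogeneous and integral, then $\hat z$ is integral.
\end{lemma}

\begin{proof}
In this proof, $z,z',z''\in Z$ and $f,g\in V$ are homogeneous.

\emph{Step 1. There is a unique lift $\hat z$ such that $\hat z[f]\in Z^+$ whenever $z\cup f=0$.}

Take any lift $\zeta$. If $z\cup f=0$, then $\zeta[f]\in[\psi(f)]+Z^+$ for some $\psi(f)\in V$, which is well defined modulo constants. Suppose also that $z\cup g=0$. Multiplying $(\zeta[f])[g]=[f](\zeta[g])$ by elements of $Z^+$ and integrating, we get
\[
\psi(f)\cup g=f\cup\psi(g).
\]
Taking $f=\tau_j$ and $g=\tau_l$ with distinct $j,l\notin I(z)$, we see from (b) that $\psi(\tau_j)=\beta\tau_j$, with one $\beta$ for all $j\notin I(z)$. Taking $g=\tau_j$ and using (b) again gives $\psi(f)=\beta f$ for every $f$ with $z\cup f=0$. So $\hat z=\zeta-\beta$ is the unique lift with the required property.

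By uniqueness, the lifting is linear on each homogeneous piece, and we extend it linearly. If $\zeta$ is integral, then $\beta\tau_j\in X$ is integral, so $\beta\in\Z$. Write $\hat Z$ for the image of the lifting, so that $Z^+=\hat Z\oplus\Q$.

\emph{Step 2. We have $\int\hat z\hat z'[f][g]=0$.}

Choose distinct $j,l\notin I(z)\cup I(z')$. By (c), write $z\cup f=z_1\cup\tau_j$ and $z'\cup g=z_1'\cup\tau_l$. Then
\begin{equation}\label{e42}
\alpha=\hat z[f]-\hat z_1[\tau_j]
\end{equation}
and $\alpha'=\hat z'[g]-\hat z_1'[\tau_l]$ lie in $R_1$, so $\int\alpha\alpha'=0$. Expanding gives
\[
\int\hat z\hat z'[f][g]=\int(\hat z[\tau_l])\hat z_1'[f]+\int(\hat z'[\tau_j])\hat z_1[g]-\int(\hat z_1[\tau_l])\hat z_1'[\tau_j].
\]
Each factor in parentheses is in $Z^+$, by (a) and Step 1. All three integrals thus vanish by \eqref{e41}.

\emph{Step 3. The elements $\hat z\hat z'$, and for $j\notin I(z)$ the elements $\hat z[\tau_j]$ and $\alpha$ of \eqref{e42}, lie in $\hat Z$.}

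We first show that they lie in $Z^+$. For $\hat z[\tau_j]$ this is Step 1, and for $\alpha$ it follows from Step 2 and (d). To treat $\hat z\hat z'\in R_1$, take any $z''$ and $g$, and choose $j\notin I(z)\cup I(z'')$. By what we just proved, $\hat z''[g]=\hat z_2[\tau_j]+\alpha''$ with $z_2\in Z$ and $\alpha''\in Z^+$. Then
\[
\int\hat z\hat z'\hat z''[g]=\int(\hat z[\tau_j])\hat z'\hat z_2+\int\hat z\hat z'\alpha''=0 ,
\]
and (d) applies.

Now let $t_l\in Z$ be the homogeneous element with $t_l(\tau_l^2)=1$, and put $\Omega_l=\hat t_l[\tau_l]^2$. We have $\int\Omega_l=1$, and $\int\hat z\,\Omega_l=0$ by Step 2. So an element $\zeta\in Z^+$ lies in $\hat Z$ as soon as $\int\zeta\Omega_l=0$ for one $l$. If $l\notin I(z)\cup I(z')$ and $f$ does not involve $\tau_l$, then $t_l\cup f=0$, and Step 1 and \eqref{e41} give
\[
\int\hat z[f]\,\Omega_l=\int(\hat z[\tau_l])(\hat t_l[f])[\tau_l]=0,\qquad
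\int\hat z\hat z'\Omega_l=\int(\hat z[\tau_l])(\hat z'[\tau_l])\hat t_l=0 .
\]
Each of the three elements is a combination of such terms, and involves at most four indices. A suitable $l$ therefore exists, which proves the claim.

\emph{Step 4.} Let $T$ be the span of the products $\hat z\hat z'$. By Step 3, $T$ is closed under multiplication by $\hat Z$. For $j\notin I(z)\cup I(z')$, Step 3 also gives
\[
\hat z\hat z'[f]=\hat z_1(\hat z'[\tau_j])+\hat z'\alpha\in T .
\]
Thus $T$ is an ideal of $R'$. Since $T\subset R_2$, the integral vanishes on $T$.
\end{proof}

Define an ideal of $R'$ and a finite dimensional $\Q$-algebra by
\[
J=\Big\{r\in R' : \int\hat z\,rr'=0\text{ for all }z\in Z,\ r'\in R'\Big\},\qquad A=R'/J .
\]
We also write $[f]$ for the image of $[f]$ in $A$.

\begin{lemma}\label{l42}
The map $V\to A$, $f\mapsto[f]$, is injective. For $f_i,g_i\in V$, the element $\sum[f_i][g_i]$ of $A$ lies in $[V]$ if and only if $\sum f_i*g_i\in V$.
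\end{lemma}

\begin{proof}
If $[f]\in J$, then $z(f*\tau_1)=\int\hat z[f][\tau_1]=0$ for all $z$, so $f$ is constant by (b). This constant is zero, since $\int\Omega_1=1$ shows that $1\notin J$.

If $\sum f_i*g_i\in V$, then $\sum[f_i][g_i]$ lies in $R_1=[V]\oplus\hat Z$, and $\hat Z\subset J$ by Lemma \ref{l41}. Conversely, suppose that $\sum[f_i][g_i]\in[V]+J$. Multiplying by $\hat z$ and integrating gives $z(\sum f_i*g_i)=0$ for all $z\in Z$, so $\sum f_i*g_i\in V$.
\end{proof}

We next show that, after a translation, the multiplication in $A$ agrees with that of polynomials up to one scalar. Let $V_0$ be the span of $1$ and $\Phi_0$.

\begin{lemma}\label{l43}
There are an integer $\kappa$ and a linear map $V_0\to A$, $f\mapsto\tilde f$, with the following properties.
\begin{enumerate}[(1)]
\item $\tilde1=\kappa$, and for $f\in\Phi_0$ we have $\tilde f=[f]-\delta_f$ with $\delta_f\in\Z$.
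\item If $f,g\in\Phi_0$, if $1,f,g$ are linearly independent, and if $h=f*g$ lies in $\Phi_0\cup\{0\}$, then $\tilde f\tilde g=\kappa\tilde h$.
\item $\tilde v^2=\kappa\,\widetilde{v^2}$ for $v\in\{\theta_1,\dots,\theta_n,\eta_1,\eta_2\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All computations take place in $A$, and angle brackets denote linear span. Fix $f\in\Phi$. By Lemma \ref{l42}, $[f][\sigma_f]=[e]$ for a unique $e\in V$. By the definition of $V$,
\[
e=(\kappa_ff+\delta_f)\sigma_f+e_0,
\]
where $\kappa_f,\delta_f\in\Q$ and $e_0$ is free of $\sigma_f$. In $R$, the product $[f][\sigma_f]$ is an integral element of $R_1$, and its component in $X$ is the class of $e$. So $e$ is integer-valued up to a constant, and therefore
\begin{equation}\label{e43}
\kappa_ff+\delta_f\ \text{ is integer-valued.}
\end{equation}
Put $\tilde f=[f]-\delta_f$.

Let $g\in\Phi$ satisfy $f*g\in V$, and write $[f][g]=[e']$. Then $[e'][\sigma_f]=[g][e]$, so $e'\sigma_f-g*e\in V$ by Lemma \ref{l42}. The coefficient of $\sigma_f^2$ shows that $e'$ is free of $\sigma_f$. The coefficient of $\sigma_f$ then shows that $e'-\kappa_f\,f*g-\delta_fg\in\langle1,f\rangle$. Hence
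\[
\tilde f\tilde g-\kappa_f[f*g]\in\langle1,[f]\rangle,\qquad\text{and likewise}\qquad
\tilde f\tilde g-\kappa_g[f*g]\in\langle1,[g]\rangle .
\]
For $f,g\in\Phi$, the polynomial $f*g$ is either $0$ or $fg$. In the second case its degree is too large for it to lie in $\langle1,f,g\rangle$, so subtracting gives $\kappa_f=\kappa_g$. In both cases, if $1,f,g$ are linearly independent, we conclude that
\begin{equation}\label{e44}
\tilde f\tilde g\equiv\kappa_f[f*g]\pmod{\Q}.
\end{equation}
Put $\kappa=\kappa_s$, which is an integer by \eqref{e43}. Taking $g=s$ shows that $\kappa_f=\kappa$ for all $f\in\Phi_0$. Then $\delta_f\in\Z$ for $f\in\Phi_0$, again by \eqref{e43}.

Suppose that $r_0+\sum r_if_i=0$ with $f_i\in\Phi_0$ and $r_i\in\Q$. Then $\gamma=\sum r_i\tilde f_i$ is a constant. By \eqref{e44},
\[
\gamma\tilde s\equiv\kappa\sum r_i[f_is]=-\kappa r_0[s]\pmod\Q ,
\]
so $\gamma=-\kappa r_0$. Thus $f\mapsto\tilde f$ extends linearly from $\Phi_0$ to $V_0$ with $\tilde1=\kappa$. This proves (1).

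Let $f,g,h$ be as in (2). By \eqref{e44}, there are $\gamma,\gamma'\in\Q$ with $\tilde f\tilde g=\kappa\tilde h+\gamma$ and $\tilde g\tilde s=\kappa\,\widetilde{gs}+\gamma'$. Note that $f*(gs)=hs\in V$. Computing $\tilde f\tilde g\tilde s$ in two ways, with the help of \eqref{e44}, gives
\[
\kappa^2[hs]+\gamma\tilde s\equiv\kappa^2[hs]+\gamma'\tilde f\pmod\Q .
\]
Since $1,[s],[f]$ are linearly independent, $\gamma=0$. This proves (2). For (3), apply (2) to the pairs $(v,v+\eta_0)$ and $(v,\eta_0)$, and subtract.
\end{proof}

So far we have not used that the action is effective. We use it now.

\begin{lemma}\label{l44}
The integer $\kappa$ is $1$ or $-1$.
\end{lemma}

\begin{proof}
Define $z\in\Lambda$ by
\[
z(h)=h(1,1)-h(1,0)-h(0,1)+h(0,0),
\]
where the arguments are $(\eta_1,\eta_2)$ and all other variables are set to zero. No monomial in $V$ is divisible by $\eta_1\eta_2$, so $z\in\Lambda_0$. It is homogeneous, so $\hat z$ is integral.

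For $i=1,2$, consider the integral elements $y_i=[\eta_i]-\delta_{\eta_i}$ and $y_i'=[\eta_i^2]-\delta_{\eta_i^2}$ of $R_1$. We have $\int\hat zy_1y_2=z(\eta_1\eta_2)=1$. By Lemma \ref{l43}(3), $y_i^2-\kappa y_i'\in J$. Hence
\begin{equation}\label{e45}
\int\hat z\,y_i^2\,r=\kappa\int\hat z\,y_i'\,r\in\kappa\Z\qquad\text{for all integral }r\in R'.
\end{equation}
Suppose that a prime $p$ divides $\kappa$; this includes the case $\kappa=0$. By Lemma \ref{l25}(2),
\[
\int(\hat z^p-\hat z)(y_1^p-y_1)(y_2^p-y_2)\equiv0\pmod p .
\]
The terms containing $\hat z^p$ vanish by Lemma \ref{l41}. The other terms containing $y_1^p$ or $y_2^p$ are divisible by $p$, by \eqref{e45}. The only term left is $-\int\hat zy_1y_2=-1$, a contradiction.
\end{proof}

\section{Proof of main results}\label{s5}

\begin{proof}[\textbf{Proof of Theorem \ref{t12}}]
Let $M_P$ be the manifold of Definition \ref{d33}. By Proposition \ref{p34}, (1) implies (2), and (2) clearly implies (3).

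Assume (3). Dividing by the finite kernel of the action, we may suppose that it is effective, so that Section \ref{s4} applies. For $f\in V_0$, put $f^*=\kappa\tilde f\in A$. Since $\kappa^2=1$ by Lemma \ref{l44}, we have $1^*=1$, and $f^*g^*=(f*g)^*$ in the cases covered by Lemma \ref{l43}(2) and (3). By induction on the degree, $m^*=m(\theta_1^*,\dots,\theta_n^*)$ for every monomial $m$ in $\theta_1,\dots,\theta_n$ of degree at most $\deg P$. By linearity, $P^*=P(\theta_1^*,\dots,\theta_n^*)$. We also have $P^*a^*=(Pa)^*$. Finally $(Pa)^*b^*=0$, because $(Pa)*b=0$. Therefore,
\[
P(\theta_1^*,\dots,\theta_n^*)\,a^*b^*=0\quad\text{in }A .
\]
On the other hand, $a*b=ab$ does not lie in $V$. By Lemma \ref{l42}, $[a][b]\notin[V]$, and so $a^*b^*\ne0$.

It follows that $P(\theta_1^*,\dots,\theta_n^*)$ is not a unit, and hence lies in a maximal ideal of $A$. Let $\chi$ be the projection onto the residue field, which has characteristic zero. By Lemma \ref{l43}(1), each $\theta_i^*$ is the image of an integral element of $R_1$. By Lemma \ref{l25}(1), $\chi(\theta_i^*)$ is an integer. Thus $(\chi(\theta_1^*),\dots,\chi(\theta_n^*))$ is an integer zero of $P$.
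\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t11}}]
Let $G$ be the polynomial of Theorem \ref{t23}, and apply the construction to $P=G(t,\cdot)$. The number of variables and the degree of $P$ are bounded independently of $t$, and hence so is $|C|$. For every sufficiently large $b$, we may therefore take $k=b+1$ in Definition \ref{d33} for all $t$. Each $M_P$ is then a spin manifold in $\cM$ with $p_1=0$ and $b_2=b$, whose invariants are computable from $t$. By Theorem \ref{t12}, it admits a non-trivial smooth circle action exactly when $G(t,\cdot)$ has an integer zero, and the same holds for continuous actions. An algorithm for either question would contradict Theorem \ref{t23}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t13}}]
If $M$ has the invariants of a Lagrangian $L$, then $M$ is diffeomorphic to $M_L$ by Theorem \ref{t21}, and Proposition \ref{p31} provides the action.

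Conversely, let $M\in\cM$ have a smooth semifree action whose fixed point set $F$ has dimension at most 2. The action makes the normal bundle $\nu$ of $F$ complex, which orients $F$. By Theorem \ref{t24}(1), $F$ has no odd rational cohomology and $\Gamma=H^*(F;\Z)$ has rank $2b_2(M)+2$. So $F$ is a non-empty union of points and spheres. Label each point by its orientation and each sphere by the Chern number of $\nu$.

Identify $H^2_{S^1}(F;\Z)$ with $\Gamma$ by setting $u=1$, and let $L\subset\Gamma$ be the image of $H^2_{S^1}(M;\Z)$. For every prime $p$ we have $M^{\Z_p}=F$, so the restriction is injective modulo $p$ by Theorem \ref{t24}(2). Hence $L$ is a direct summand of rank $b_2(M)+1$. It contains the image $1$ of $u$, and $L/\Z1=H^2(M;\Z)$.

At $u=1$, the inverse of $e(\nu)$ is $1$ at a point and $1-c\omega$ on a sphere. By Theorem \ref{t24}(3), integration over $M$ is therefore given by the functional $\int$ on $\Gamma$. It vanishes on classes of degree 4, so $L$ is a Lagrangian. It also shows that the cup product form of $M$ is $\int yy'y''$. The equivariant classes $p_1$ and $w_2$ restrict to $\rho$ and $w\bmod2$, so $M$ has the invariants of $L$.
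\end{proof}

\end{document}
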